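\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{THM}{Theorem}[section]
\newtheorem{COR}[THM]{Corollary}
\newtheorem{EXA}[THM]{Example}
\newtheorem{REM}[THM]{Remark}
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{PRP}[THM]{Proposition}
\newtheorem{DEF}[THM]{Definition}
\newtheorem{CON}[THM]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\boldsymbol{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}

\title{On the absence of a recurrent phase for\\ once-reinforced random walk with long jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Once-reinforced random walk on $\Z^d$ is expected to be recurrent when the reinforcement is strong. We show that this fails after an arbitrarily small long-range perturbation of the underlying walk. If a step $z$ has initial weight at least $c|z|^{-d-\alpha}$, with $\alpha<d/2$, then for \emph{every} value of the multiplicative reinforcement parameter the walk is transient and its range grows linearly. For $d\ge5$ this allows steps of finite variance. In that case we prove a non-degenerate invariance principle for every reinforcement, with or without bias, and we show that the speed and the density of the range are continuously differentiable in the reinforcement. Transience holds on arbitrary countable groups under a condition on the sizes of the weights alone, and it survives linear reinforcement of any strength.
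\end{abstract}

\section{Introduction}

Once-reinforced random walk goes back to Davis \cite{Dav90}. The weight of an edge is multiplied by a constant $a$ when the edge is first crossed, and never changes again. On $\Z^d$ with $d\ge3$, Sidoravicius and Beffara conjectured a phase transition (see \cite{Koz12,EK26}). The walk should be transient and diffusive for $a$ close to $1$. For large $a$ it should be recurrent, and should fill a ball of radius about $n^{1/(d+1)}$ by time $n$. Linearly reinforced walks are known to be recurrent at strong reinforcement on all graphs of bounded degree \cite{ACK14,ST15}.

On trees the model is well understood. It is transient for every $a$ on regular trees \cite{DKL02}, while it has a phase transition on some trees of polynomial growth \cite{KS18,CKS20}. Collevecchio, Holmes and Kious \cite{CHK} replaced the underlying simple random walk by a biased one, and found that strong multiplicative reinforcement can make even a ballistic walk recurrent. On $\Z^d$, transience and an invariance principle were recently obtained for $a$ close to $1$, by Elboim and Kozma \cite{EK26} for $d\ge6$ and by Collevecchio and Tarr\`es \cite{CT26} for $d\ge4$. For arbitrary $a\ge1$ there are bounds on the range \cite{CT25,BP26}, the best being the lower bound $cn^{d/(d+1)}$ of Bou-Rabee and Peres. These do not decide between recurrence and transience.

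In this paper we apply multiplicative reinforcement, as in \cite{CHK}, to a random walk that occasionally makes a long jump. Our first main result, Theorem \ref{thm:trans}, says that such a walk has no recurrent phase. Our second, Theorem \ref{thm:clt}, says that if the steps have finite variance then the walk converges to Brownian motion for all $a\in(0,\infty)$. Hence the conjectured transition is not universal among finite-variance walks on $\Z^d$ (Corollary \ref{cor:main}). To our knowledge, these are the first results that determine the type and the scaling limit of a once-reinforced symmetric walk on $\Z^d$, $d\ge2$, at all reinforcement strengths. We do not settle the conjecture for the nearest neighbour walk, since our proofs need unbounded steps.

The proofs have no small parameter, and use no a priori information on the motion between long jumps. When a walk jumps to a uniform point of a large set, the position of its future relative to its past is randomised, whatever the shapes of the two pieces. This produces cut times, and then a stationary version of the walk. For the invariance principle we show that the error made by erasing the whole past is bounded in $L^2$, uniformly in time.

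Several ingredients come from earlier work. Cut times were used by Bolthausen, Sznitman and Zeitouni \cite{BSZ03} for walks in random environment, some of whose coordinates perform a simple random walk. Our walk has no such autonomous component. The comparison of a walk with a restarted copy, and the control of heavily visited sets by an induction on scales, are central in \cite{ES22,EK26,CT26}. The rejection sampling construction of Section \ref{sec:coupling} also appears in \cite{CT26}, and the last step is Gordin's martingale approximation \cite{Gor69}. For the vertex-reinforced jump process, transience due to long jumps was proved by Disertori, Merkl and Rolles \cite{DMR23}, using a supersymmetric representation that is not available here.

\subsection{The model}

Let $G$ be a countable group with identity $o$, and let $w$ be a probability measure on $G\setminus\{o\}$. We do not require $w$ to be symmetric, so the underlying walk may be biased. An edge is an unordered pair of distinct points of $G$. Fix $a>0$ and set $X_0=o$. Given $X_0,\dots,X_n$, let
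\[
W_n(x,z)=\begin{cases}
a\,w(z), & \text{if }\{x,xz\}=\{X_{k-1},X_k\}\text{ for some }1\le k\le n,\\
w(z), & \text{otherwise},
\end{cases}
\]
and let
\begin{equation}\label{eq:model}
\P(X_{n+1}=X_nz\mid X_0,\dots,X_n)=\frac{W_n(X_n,z)}{\sum_{z'}W_n(X_n,z')}.
\end{equation}
We call $\X=(X_n)_{n\ge0}$ the once-reinforced walk with step law $w$. The classical model corresponds to the uniform measure $w_0$ on the $2d$ unit vectors of $\Z^d$. Write $R_n=|\{X_0,\dots,X_n\}|$. We say that $\X$ is transient if, almost surely, it visits each site finitely often.

Our only assumption is that $w$ has enough atoms of each size:
\begin{equation}\label{H}
\begin{gathered}
\text{there are $c>0$, $\beta\in(1,3/2)$ and distinct $z_1,z_2,\ldots\in G$}\\
\text{such that }w(z_k)\ge ck^{-\beta}\text{ for all }k\ge1.
\end{gathered}
\end{equation}

\begin{EXA}[The lattice]\label{exa:lattice}
Let $G=\Z^d$, and suppose that for some $c>0$ and $\alpha\in(0,d/2)$,
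\begin{equation}\label{Hd}
w(z)\ge c|z|^{-d-\alpha}\qquad\text{for all }z\ne0.
\end{equation}
Listing the sites by increasing norm gives \eqref{H} with $\beta=1+\alpha/d$.
\end{EXA}

\begin{EXA}[Finitely generated groups]
Let $G$ be infinite and finitely generated. List $G\setminus\{o\}$ by increasing word length, give $z_k$ a mass proportional to $k^{-\beta}$ with $\beta\in(7/5,3/2)$, and symmetrise. Then \eqref{H} holds. If balls of radius $r$ have volume at least $cr^5$, then $w$ has a finite second moment. If $G$ has exponential growth, then $w$ has a finite exponential moment.
\end{EXA}

\begin{THM}\label{thm:trans}
Assume \eqref{H}. For every $a>0$:
\begin{itemize}
\item[$(1)$] $\X$ is transient;
\item[$(2)$] $R_n/n$ converges almost surely to a constant $\rho(a)>0$.
\end{itemize}
Moreover, if $G=\Z^d$ and $\sum_z|z|w(z)<\infty$, then $X_n/n$ converges almost surely to a constant $v(a)$.
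\end{THM}

The second main result concerns steps of finite variance. This is compatible with \eqref{Hd} exactly when $d\ge5$.

\begin{THM}\label{thm:clt}
Let $G=\Z^d$. Assume \eqref{Hd} and $\sum_z|z|^2w(z)<\infty$. For every $a>0$ there is a positive definite matrix $\Sigma(a)$ such that
\[
\left(\frac{X_{\lfloor nt\rfloor}-ntv(a)}{\sqrt n}\right)_{t\ge0}
\]
converges in law, in the Skorokhod topology, to Brownian motion with covariance $\Sigma(a)$. On $(0,\infty)$, the function $\Sigma$ is continuous, and $\rho$ and $v$ are continuously differentiable.
\end{THM}

If $w$ has the symmetries of the lattice, then $v(a)=0$ and $\Sigma(a)$ is a multiple of the identity. This gives the following.

\begin{COR}\label{cor:main}
Let $d\ge5$, $2<\alpha<d/2$ and $\vep\in(0,1]$. Let $w=(1-\vep)w_0+\vep w_\alpha$, where $w_\alpha$ is the probability measure on $\Z^d\setminus\{0\}$ proportional to $|z|^{-d-\alpha}$. Then $w$ has finite moments of all orders less than $\alpha$. For every $a>0$, the once-reinforced walk is transient, has linear range, and converges under diffusive scaling to a non-degenerate isotropic Brownian motion.
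\end{COR}

\begin{REM}
The order of the quantifiers is the point here. The dimension and the step law are fixed first, and $a$ is then arbitrary. In particular, for $d\ge5$, no condition on moments of order less than $d/2$ can imply recurrence at strong reinforcement.
\end{REM}

Transience does not depend on the reinforcement being bounded. Let $f\colon\Z_+\to[1,\infty)$ with $f(0)=1$. Define the $f$-reinforced walk by \eqref{eq:model}, with $W_n(x,z)=f(k)w(z)$ if $\{x,xz\}$ has been crossed $k$ times by time $n$. Linear reinforcement is the case $f(k)=1+\delta k$.

\begin{THM}\label{thm:general}
Assume \eqref{H}, and that $w(z)=w(z^{-1})$ for all $z$. The $f$-reinforced walk is transient if and only if $\sum_k1/f(k)=\infty$.
\end{THM}

\begin{REM}
It matters that the reinforcement is multiplicative, so that a long edge is still light after its first crossing. Our proofs do not cover the additive reinforcement of \cite{CHK}.
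\end{REM}

Here is a heuristic for the condition $\alpha<d/2$. In $n$ steps the walker makes a jump of length about $n^{1/\alpha}$, which has about $n^{d/\alpha}$ possible values. At most $n^2$ of these values bring the next $n$ steps into contact with the previous ones. For $d/2\le\alpha<d$ such contacts can no longer be ruled out, although the jumps alone still spread the walk over far more than $n$ sites. We expect the following, but we have no proof.

\begin{CON}
Let $w$ be symmetric on $\Z^d$ and comparable to $|z|^{-d-\alpha}$, with $0<\alpha<d$. Then $\X$ is transient for every $a>0$.
\end{CON}

Theorem \ref{thm:trans} is proved in Section \ref{sec:trans}, Theorem \ref{thm:clt} in Section \ref{sec:clt}, and Theorem \ref{thm:general} in Section \ref{sec:general}.

\section{Proof of Theorem \ref{thm:trans}}\label{sec:trans}

We first build, on one probability space, a walk started afresh at each time $r\in\Z$. We then show that any two of these walks eventually take the same steps. Set
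\[
\kappa=\min(a,1/a),\qquad \gamma=\frac1{\beta-1}>2.
\]
Constants denoted by $C$ may change from line to line. They may depend on $w$, and they depend on $a$ only through a positive lower bound on $\kappa$.

\subsection{A coupling of walks started at different times}\label{sec:coupling}

For $n\in\Z$ and $j\ge1$, let $Z_{n,j}$ have law $w$, and let $U_{n,j}$ and $V_n$ be uniform on $[0,1]$, all these variables being independent. Write
\[
\xi_n=\big((Z_{n,j},U_{n,j})_{j\ge1},V_n\big),\qquad \F_n=\sigma(\xi_m:m\le n),\qquad Z_n=Z_{n,1}.
\]
For $r\in\Z$ we define $\X^r=(X^r_n)_{n\ge r}$, started from $X^r_r=o$ with no edge crossed. At step $n>r$, a walker at $x$ tests the edges $\{x,xZ_{n,j}\}$ for $j=1,2,\dots$, and crosses the first one that is accepted. The $j$-th edge is accepted if
\[
U_{n,j}\le\begin{cases}
a/\max(a,1), & \text{when $\X^r$ has already crossed it},\\
1/\max(a,1), & \text{otherwise}.
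\end{cases}
\]
This is rejection sampling for \eqref{eq:model}, so we may take $\X=\X^0$. Both thresholds are at least $\kappa$. Hence at most
\[
J_n=\min\{j:U_{n,j}\le\kappa\}
\]
edges are tested, and $\E[J_n]=1/\kappa$. If $J_n=1$, then every walk takes the step $Z_n$.

We write $X^r[m,n]=\{X^r_k:m\le k\le n\}$. The $n$-th step and the age of the current site are
\[
\Delta^r_n=(X^r_{n-1})^{-1}X^r_n,\qquad A^r_n=n-\min\{m\ge r:X^r_m=X^r_n\}.
\]
Let $K^r_n$ be the set of $z$ such that $\X^r$ has crossed $\{X^r_n,X^r_nz\}$ by time $n$. Then $\Delta^r_{n+1}$ is a function of $K^r_n$ and $\xi_{n+1}$. Finally, let
\[
Q^s_n=\{o\}\cup\{X^s_{m-1}Z_{m,j}:s<m\le n,\ j\le J_m\}.
\]
This set depends only on $\xi_{s+1},\dots,\xi_n$. It contains both endpoints of every edge tested by $\X^s$ up to time $n$.

\begin{DEF}
For $r<s\le n$, define the events
\begin{align*}
\mathcal C^r(s,n)&=\{J_s=1,\ X^r[r,s-1]\cap X^r[s,n]=\varnothing\},\\
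\mathcal D^r(s,n)&=\{J_s=1,\ X^r[r,s-1]\cap X^r_{s-1}Z_sQ^s_n=\varnothing\}.
\end{align*}
\end{DEF}

Both events decrease with $n$. The first says that $s$ is a cut time up to time $n$. The second is a sufficient condition whose probability is easy to estimate.

\begin{LEM}\label{lem:cut}
Let $r<s\le n$.
\begin{itemize}
\item[(i)] On $\mathcal C^r(s,n)$, we have $\Delta^r_m=\Delta^{s-1}_m$ for $s\le m\le n+1$. Also $K^r_m=K^{s-1}_m$ and $A^r_m=A^{s-1}_m$ for $s\le m\le n$.
\item[(ii)] On $\mathcal D^r(s,n)$, we have $X^r_m=X^r_{s-1}Z_sX^s_m$ for $s\le m\le n$. In particular $\mathcal D^r(s,n)\subset\mathcal C^r(s,n)$.
\end{itemize}
\end{LEM}

\begin{proof}
(i) Both walks take the step $Z_s$ at time $s$. Suppose that their steps agree at times $s,\dots,m$, where $m\le n$. Since $X^r_m\notin X^r[r,s-1]$, no edge crossed by $\X^r$ up to time $s-1$ is incident to $X^r_m$. Therefore $K^r_m=K^{s-1}_m$, and the next steps agree. The ages agree because the first visit to $X^r_m$ occurs at a time in $[s,m]$.

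(ii) We use induction on $m$, the case $m=s$ being clear. Each edge crossed by $\X^r$ up to time $s$ has an endpoint in $X^r[r,s-1]$. An edge tested by $\X^s$ up to time $n$, once translated by $X^r_{s-1}Z_s$, has no endpoint in that set. By the induction hypothesis, the translated edge is thus reinforced for $\X^r$ exactly when the original edge is reinforced for $\X^s$. So the two walks accept the same proposal.
\end{proof}

\subsection{Long jumps}

For $t\ge1$, let $S_t=\{z_1,\dots,z_{\lceil t^\gamma\rceil}\}$, so that $t^\gamma\le|S_t|\le2t^\gamma$. Since $\beta\gamma=1+\gamma$, assumption \eqref{H} gives $w(z)\ge c_0t^{-1-\gamma}$ on $S_t$, with $c_0=c/4$.

\begin{DEF}\label{def:jump}
A time $n$ is a $t$-jump if $J_n=1$, $Z_n\in S_t$ and $V_nw(Z_n)\le c_0t^{-1-\gamma}$.
\end{DEF}

This event depends only on $\xi_n$, and its probability is $\kappa c_0t^{-1-\gamma}|S_t|\ge\kappa c_0/t$. Conditionally on it, $Z_n$ is uniform on $S_t$.

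\begin{LEM}\label{lem:jump}
Let $\sigma\ge r$ be a finite stopping time, and let $s$ be the first $t$-jump strictly after $\sigma$. Let $\G\supset\F_\sigma$ be the $\sigma$-field generated by $s$ and $(\xi_m)_{m<s}$. For every integer $\ell\ge1$:
\begin{itemize}
\item[(i)] $\P(s-\sigma>\ell\mid\F_\sigma)\le\exp(-\kappa c_0\ell/t)$;
\item[(ii)] given $\G$, the step $Z_s$ is uniform on $S_t$ and independent of $(\xi_{s+k})_{k\ge1}$, and this sequence has the law of $(\xi_k)_{k\ge1}$;
\item[(iii)] we have
\[
\P\big(\mathcal D^r(s,s+\ell)^c\mid\G\big)\le\frac{2\ell}{\kappa t^{\gamma}}\max_{x,y\in G}\big|X^r[r,s-1]\cap xS_ty\big|.
\]
\end{itemize}
\end{LEM}

\begin{proof}
The event $\{s=n\}$ is the intersection of an event of $\F_{n-1}$ with the event that $n$ is a $t$-jump. This gives (i) and (ii). For (iii), condition also on $Q=Q^s_{s+\ell}$. For each $y\in Q$, the point $X^r_{s-1}Z_sy$ is uniform on $X^r_{s-1}S_ty$. Take a union bound over $y$, and use $\E[|Q|\mid\G]\le1+\ell/\kappa\le2\ell/\kappa$.
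\end{proof}

For the rest of the paper, fix $\lambda\in(2/\gamma,1)$ and set $\theta=\min(1,\lambda\gamma-2)>0$.

\begin{COR}\label{cor:cut}
Let $T\ge1$ and $r\in[-T,0]$ be integers, and let $s$ be the first $T^\lambda$-jump after time $0$. With probability at least $1-CT^{-\theta}$, we have $s\le T$ and $\mathcal D^r(s,3T)$ occurs.
\end{COR}

\begin{proof}
Apply Lemma \ref{lem:jump} with $\sigma=0$. By (i), $\P(s>T)\le\exp(-\kappa c_0T^{1-\lambda})$. If $s\le T$, then $|X^r[r,s-1]|\le2T$. So the bound in (iii), with $\ell=3T$, is at most $12\kappa^{-1}T^{2-\lambda\gamma}$.
\end{proof}

Note that $s$ does not depend on $r$. The same jump can therefore serve as a cut time for two walks at once.

\subsection{Proof of transience}

\begin{proof}[Proof of Theorem \ref{thm:trans}$(1)$]
Use Corollary \ref{cor:cut} with $r=-T$, and shift time by $T$. By Lemma \ref{lem:cut}(ii),
\begin{equation}\label{eq:disjoint}
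\P\big(X[0,T]\cap X[2T,4T]\ne\varnothing\big)\le CT^{-\theta}.
\end{equation}
By the Borel--Cantelli lemma, almost surely $X[0,2^k]$ and $X[2^{k+1},2^{k+2}]$ are disjoint for all large $k$. A visited site belongs to the first set for all large $k$, so it is visited only finitely often.
\end{proof}

\subsection{A stationary version, the range and the speed}

Let $Y^r_n=(\Delta^r_n,A^r_n)$. It takes values in a countable set, which we give the discrete topology.

\begin{PRP}\label{prp:stat}
For each $n$, as $r\to-\infty$, the variable $Y^r_n$ converges in probability to an $\F_n$-measurable limit $Y_n=(\Delta_n,A_n)$. For $n\ge0$ the convergence is almost sure along $r=-2^k$. The sequence $(\xi_n,Y_n)_{n\in\Z}$ is stationary and ergodic. Almost surely, $Y^0_n=Y_n$ for all large $n$.
\end{PRP}

\begin{proof}
By Corollary \ref{cor:cut} and Lemma \ref{lem:cut}, for $r,r'\in[-T,0]$,
\begin{equation}\label{eq:agree}
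\P\big(Y^r_n\ne Y^{r'}_n\text{ for some }n\in[T,3T]\big)\le CT^{-\theta}.
\end{equation}
After a shift of time, this gives $\P(Y^r_n\ne Y^{r'}_n)\le C(n-r)^{-\theta}$ whenever $r'\le r<n$ and $n-r'\le2(n-r)$. Summing over dyadic scales removes the last restriction. Hence the limit $Y_n$ exists. It is a fixed function of $(\xi_n,\xi_{n-1},\dots)$, which implies stationarity and ergodicity.

For $T=2^k$, consider the two events
\[
\{Y^0_n\ne Y^{-T}_n\text{ for some }n\in[T,2T]\},\qquad
\{Y^{-T}_n\ne Y^{-2T}_n\text{ for some }n\in[0,2T]\}.
\]
By \eqref{eq:agree}, shifted by $-T$ for the second event, each has probability at most $C2^{-\theta k}$. So almost surely neither occurs for large $k$. This gives the almost sure convergence. It also shows that, for $k$ large and $2^k\le n\le2^{k+1}$,
\[
Y^0_n=Y^{-2^k}_n=Y^{-2^{k+1}}_n=\dots=Y_n.\qedhere
\]
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:trans}]
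We have $R_n=1+\#\{1\le m\le n:A^0_m=0\}$. By Proposition \ref{prp:stat} and the ergodic theorem, $R_n/n$ converges almost surely to $\rho(a)=\P(A_0=0)$. If $A^r_0=j$, then $A^r_{-j}=0$. Letting $r\to-\infty$ and using stationarity, we get $\P(A_0=j)\le\rho(a)$ for every $j$. Since $A_0$ is finite, $\rho(a)>0$.

Now let $G=\Z^d$ and define
\begin{equation}\label{eq:M}
M_n=\sum_{j\le J_n}|Z_{n,j}|.
\end{equation}
This bounds $|\Delta_n|$ and every $|\Delta^r_n|$. It is integrable if $w$ has a first moment. In that case the ergodic theorem gives $X_n/n\to v(a)=\E[\Delta_0]$ almost surely.
\end{proof}

\section{Diffusivity}\label{sec:clt}

In this section we work under the assumptions of Theorem \ref{thm:clt}. We use additive notation, and we list the $z_k$ by increasing norm. The variables \eqref{eq:M} now satisfy $\|M_n\|_2\le C$, where $\|\cdot\|_2$ is the norm of $L^2(\P)$.

By \eqref{eq:agree}, two coupled walks disagree at times of order $T$ with probability at most $CT^{-\theta}$. As $\theta$ may be very small, this is not enough for an invariance principle. We also need to know that, when they do disagree, they disagree at very few times. We state this estimate and its consequence in Section \ref{sec:statements}, prove it in Section \ref{sec:few}, and conclude in Section \ref{sec:end}.

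\subsection{General statements}\label{sec:statements}

Fix an integer $T\ge1$.

\begin{DEF}
A time $n\in[0,3T]$ is bad if there is no $s\in[1,n]$ for which both $\mathcal C^0(s,n)$ and $\mathcal C^{-T}(s,n)$ occur. Let $N_T$ be the number of bad times.
\end{DEF}

The event that $n$ is bad belongs to $\F_n$. By Lemma \ref{lem:cut}(i),
\begin{equation}\label{eq:notbad}
n\text{ is not bad}\quad\Longrightarrow\quad
\Delta^0_{n+1}=\Delta^{-T}_{n+1},\quad K^0_n=K^{-T}_n,\quad A^0_n=A^{-T}_n.
\end{equation}

\begin{PRP}\label{prp:few}
For every $\eta>0$ there is a constant $C_\eta$ such that $\P(N_T>T^\eta)\le C_\eta T^{-3}$ for all $T\ge1$.
\end{PRP}

We will combine this with an elementary bound. Let $b_n\in\{0,1\}$ be $\F_n$-measurable, for $n$ in a finite set, and let $N=\sum_nb_n$. Then
\begin{equation}\label{eq:wald}
\Big\|\sum_nb_nM_{n+1}\Big\|_2\le\E[M_0]\,\|N\|_2+\|M_0\|_2\sqrt{\E[N]}\le C\|N\|_2.
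\end{equation}
Indeed, the variables $b_n(M_{n+1}-\E[M_0])$ are orthogonal, and $N\le N^2$.

\begin{PRP}\label{prp:L2}
The variable $D=\sum_{n\ge1}|\Delta_n-\Delta^0_n|$ belongs to $L^2$.
\end{PRP}

\begin{proof}[Proof, assuming Proposition \ref{prp:few}]
Let $N'_T$ be the number of bad times in $[T,3T]$. Corollary \ref{cor:cut} gives $\P(N'_T>0)\le CT^{-\theta}$. Taking $\eta=\theta/4$, we get
\[
\E[(N'_T)^2]\le T^{\theta/2}\,\P(N'_T>0)+(3T)^2\,\P(N_T>T^{\theta/4})\le CT^{-\theta/2}.
\]
Define
\[
D_T=\sum_{n=T+1}^{3T}|\Delta^0_n-\Delta^{-T}_n|,\qquad
D'_T=\sum_{n=1}^{2T}|\Delta^{-T}_n-\Delta^{-2T}_n|.
\]
These two variables have the same law. By \eqref{eq:notbad} and \eqref{eq:wald}, $\|D_T\|_2\le CT^{-\theta/4}$. For $2^k<n\le2^{k+1}$, Proposition \ref{prp:stat} gives
\[
|\Delta^0_n-\Delta_n|\le|\Delta^0_n-\Delta^{-2^k}_n|+\sum_{j\ge k}|\Delta^{-2^j}_n-\Delta^{-2^{j+1}}_n|.
\]
Summing over $n$, we find $D\le2M_1+\sum_{k\ge0}(D_{2^k}+D'_{2^k})$, and this series converges in $L^2$.
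\end{proof}

\subsection{Proof of Proposition \ref{prp:few}}\label{sec:few}

We show that the past is sparse, in the sense that no translate of $S_t$ contains much more than $t$ of its points. From a sparse past the walker can quickly escape for good, by a sequence of longer and longer jumps. In turn, the ability to escape using large scales implies sparseness at the next smaller scale.

Let $i_0=\lceil6/(\gamma-2)\rceil$. Fix an integer $L>i_0$ with $(i_0+2)/L<\eta$, and set $q=\lceil T^{1/L}\rceil$. We may assume that $T$, and hence $q$, is large in terms of $L$, $w$ and a lower bound on $\kappa$. Write $S^j=S_{q^j}$.

\begin{DEF}
Let $r\in\{0,-T\}$. We say that $\X^r$ is $j$-sparse at time $n$ if every translate of $S^j$ contains at most $2q^{j+3}$ points of $X^r[r,n]$. For $i_0\le i\le L+1$, define the stopping time
\[
\zeta^r_i=3T\wedge\inf\{n\ge r:\text{$\X^r$ is not $j$-sparse at time $n$, for some }j\in[i,L]\}.
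\]
\end{DEF}

Thus $\zeta^r_{i_0}\le\dots\le\zeta^r_{L+1}=3T$.

We will use the following counting principle twice. Suppose that some times in a finite interval are marked, and that the event that $n$ is marked belongs to $\F_n$. Let $h\ge1$ be an integer. Suppose that, for every stopping time $\sigma$ in the interval, the conditional probability given $\F_\sigma$ of more than $h$ marked times $n\ge\sigma$ is at most $1/2$. Then
\begin{equation}\label{eq:count}
\P(\text{there are more than $qh$ marked times})\le2^{-q}.
\end{equation}
To see this, apply the assumption at the marked times numbered $1,h+1,\dots,(q-1)h+1$.

\subsubsection{Escaping from a sparse past}

Let $r\in\{0,-T\}$ and $i\in[i_0,L]$, and let $\sigma$ be a stopping time with values in $[r,3T]$. Set $s_{i-1}=\sigma$. For $j=i,\dots,L$, let $s_j$ be the first $q^j$-jump after $s_{j-1}$. Let $\mathcal E^r(\sigma,i)$ be the event that, for every $j\in[i,L]$,
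\begin{itemize}
\item $s_j-s_{j-1}\le q^{j+1}$, and
\item either $s_j>\zeta^r_i$, or $\mathcal D^r(s_j,s_j+q^{j+2})$ occurs.
\end{itemize}

\begin{LEM}\label{lem:escape}
We have $\P(\mathcal E^r(\sigma,i)\mid\F_\sigma)\ge3/4$. On this event the following holds for each $n\in[\sigma+q^{i+1},\zeta^r_i]$. If $j$ is the largest index in $[i,L]$ with $s_j\le n$, then $n\le s_j+q^{j+2}$ and $\mathcal D^r(s_j,n)$ occurs.
\end{LEM}

\begin{proof}
Apply Lemma \ref{lem:jump} at the stopping time $s_{j-1}$, with $t=q^j$. The first condition fails with probability at most $e^{-\kappa c_0q}$. The event $\{s_j\le\zeta^r_i\}$ belongs to the $\sigma$-field $\G$ of that lemma, and it implies that $\X^r$ is $j$-sparse at time $s_j-1$. So the second condition fails with probability at most
\[
\frac{2q^{j+2}}{\kappa q^{\gamma j}}\cdot2q^{j+3}=\frac4\kappa\,q^{5-(\gamma-2)j}\le\frac4{\kappa q},
\]
by the choice of $i_0$. The sum of these bounds over $j$ is at most $1/4$ for large $q$.

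For the second claim, the index $j$ exists because $s_i\le\sigma+q^{i+1}$. If $j<L$, then $n<s_{j+1}\le s_j+q^{j+2}$. If $j=L$, then $n-s_j\le4T\le q^{L+2}$. As $s_j\le n\le\zeta^r_i$, the second condition gives $\mathcal D^r(s_j,n)$.
\end{proof}

\subsubsection{The past is sparse}

\begin{LEM}\label{lem:sparse}
For $r\in\{0,-T\}$ and $i\in[i_0,L]$,
\[
\P(\zeta^r_i<\zeta^r_{i+1})\le(4T+1)\,|S^i|\,2^{-q}.
\]
\end{LEM}

\begin{proof}
If $i=L$ the event is empty, because $|X^r[r,3T]|\le4T+1\le2q^{L+3}$. Let $i<L$. Fix $n_0\in[r,3T]$ and $z\in S^i$, and consider the $\F_{n_0}$-measurable set
\begin{equation}\label{eq:B}
B=X^r_{n_0}-z+S^i.
\end{equation}
Mark a time $n\in[n_0,3T]$ if $n\le\zeta^r_{i+1}$ and $X^r_n\in B$.

Let $\sigma$ be a stopping time in $[n_0,3T]$, and let $s_{i+1},\dots,s_L$ be the jump times used to define $\mathcal E^r(\sigma,i+1)$. On that event, by Lemmas \ref{lem:escape} and \ref{lem:cut}(ii), the number of marked times $n\ge\sigma$ is at most $q^{i+2}+\sum_{j=i+1}^LO_j$, where
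\[
O_j=\#\big\{n\in[s_j,s_j+q^{j+2}]:X^r_{s_j-1}+Z_{s_j}+X^{s_j}_n\in B\big\}.
\]
By Lemma \ref{lem:jump}(ii),
\[
\E[O_j\mid\F_\sigma]\le(q^{j+2}+1)\frac{|S^i|}{|S^j|}\le4q^{\,i+2-(\gamma-1)(j-i)}\le4q^{i+1}.
\]
By Markov's inequality, $\sum_jO_j>q^{i+2}$ has conditional probability at most $4L/q\le1/4$. So the counting principle applies with $h=2q^{i+2}$. By \eqref{eq:count}, the probability of more than $2q^{i+3}$ marked times is at most $2^{-q}$.

If $\zeta^r_i<\zeta^r_{i+1}$, then some translate of $S^i$ contains more than $2q^{i+3}$ points of $X^r[r,\zeta^r_{i+1}]$. This translate has the form \eqref{eq:B}, where $n_0$ is the time at which it is first visited. A union bound over $n_0$ and $z$ completes the proof.
\end{proof}

\subsubsection{Counting the bad times}

\begin{proof}[Proof of Proposition \ref{prp:few}]
Let $\zeta=\zeta^0_{i_0}\wedge\zeta^{-T}_{i_0}$, and mark the bad times in $[0,\zeta]$. Let $\sigma$ be a stopping time in $[0,3T]$. By Lemma \ref{lem:escape}, the event $\mathcal E^0(\sigma,i_0)\cap\mathcal E^{-T}(\sigma,i_0)$ has conditional probability at least $1/2$. The times $s_j$ are the same for the two walks. Hence, on this event, no time in $[\sigma+q^{i_0+1},\zeta]$ is bad. So \eqref{eq:count} applies with $h=q^{i_0+1}$. Together with Lemma \ref{lem:sparse}, it gives
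\[
\P(N_T>q^{i_0+2})\le2^{-q}+\P(\zeta<3T)\le\big(1+2L(4T+1)|S^L|\big)2^{-q}.
\]
The right-hand side decays faster than any power of $T$, and $q^{i_0+2}\le T^\eta$ for large $T$.
\end{proof}

\subsection{Conclusion and proof of Theorem \ref{thm:clt}}\label{sec:end}

\subsubsection{The invariance principle}

We use the classical martingale invariance principle, in the following form (a consequence of \cite[Theorem 7.1.4]{EtK86} and the ergodic theorem). Let $(\mu_n)$ be a stationary ergodic sequence of square integrable martingale differences in $\R^d$. Then $(n^{-1/2}\sum_{1\le k\le nt}\mu_k)_{t\ge0}$ converges in law to Brownian motion with covariance $\Cov(\mu_1)$.

Write $v=v(a)$. For $n\ge1$, the step $\Delta^0_n$ is independent of $\F_0$. Therefore
\[
\E[\Delta_n\mid\F_0]-v=\E[\Delta_n-\Delta^0_n\mid\F_0]-\E[\Delta_n-\Delta^0_n].
\]
The norms of these vectors have sum at most $\E[D\mid\F_0]+\E[D]$, which is in $L^2$ by Proposition \ref{prp:L2}. Hence the series
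\[
g_m=\sum_{n>m}\big(\E[\Delta_n\mid\F_m]-v\big)
\]
converges in $L^2$. The sequence $\mu_n=\Delta_n-v+g_n-g_{n-1}$ is stationary, ergodic, adapted and square integrable, and $\E[\mu_n\mid\F_{n-1}]=0$. Moreover,
\begin{equation}\label{eq:mart}
\Big|X_n-nv-\sum_{k=1}^n\mu_k\Big|\le D+|g_0|+|g_n|.
\end{equation}
The $g_n$ are identically distributed and in $L^2$, so $\max_{0\le k\le n}|g_k|=o(\sqrt n)$ almost surely. This proves the invariance principle, with $\Sigma(a)=\Cov(\mu_1)$. It also follows from \eqref{eq:mart} that
\begin{equation}\label{eq:moments}
\E[X_n]/n\to v(a),\qquad \Cov(X_n)/n\to\Sigma(a).
\end{equation}

\subsubsection{Non-degeneracy}

Suppose that $u\cdot\Sigma(a)u=0$ for a unit vector $u$. By \eqref{eq:mart}, the sequence $u\cdot(X_T-Tv)$ is then bounded in $L^2$, and so is tight.

Let $t=T^\lambda$, and let $s$ be the first $t$-jump after time $0$. By Corollary \ref{cor:cut} and Lemma \ref{lem:cut}(ii), with probability at least $1-CT^{-\theta}$ we have $s\le T$ and
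\[
X_T=X_{s-1}+Z_s+X^s_T.
\]
Given $s\le T$ and the other two terms, $Z_s$ is uniform on $S_t$. This set has at least $t^\gamma$ points and lies in a ball of radius $Ct^{\gamma/d}$. So a slab of width $2h$, with $h\ge1$, contains a fraction at most $Cht^{-\gamma/d}$ of it. Therefore, for each fixed $h\ge1$,
\[
\P\big(|u\cdot(X_T-Tv)|\le h\big)\le CT^{-\theta}+ChT^{-\lambda\gamma/d}\longrightarrow0.
\]
This contradicts tightness. Hence $\Sigma(a)$ is positive definite.

\subsubsection{Dependence on the reinforcement}

Let $H_T$ be the derivative in $a$ of the logarithm of the probability of the path $(X_0,\dots,X_T)$. By \eqref{eq:model},
\[
H_T=\sum_{n=0}^{T-1}\left(\frac1a\mathbf 1_{\{\Delta^0_{n+1}\in K^0_n\}}-\frac{w(K^0_n)}{1+(a-1)w(K^0_n)}\right),
\]
and each term is at most $1/a$ in absolute value. Let $\Phi_T=(X_T,R_T,H_T)$ and $\Gamma_T(a)=\Cov(\Phi_T)/T$. The probability of a path is at most $\kappa^{-T}$ times its probability under the unreinforced walk. So, by dominated convergence, $\Gamma_T$ is continuous in $a$, we have $\E[H_T]=0$, and
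\begin{equation}\label{eq:deriv}
\frac{d}{da}\E[X_T]=\Cov(X_T,H_T),\qquad \frac{d}{da}\E[R_T]=\Cov(R_T,H_T).
\end{equation}

Compute $\Phi_{2T}$ from the walk $\X^{-T}$ on the time interval $[-T,T]$, and compare its second half with $\X^0$. By \eqref{eq:notbad}, \eqref{eq:wald} and Proposition \ref{prp:few} with $\eta=1/4$, it is the sum of two independent copies of $\Phi_T$ and an error of $L^2$ norm at most $CT^{1/4}$. The triangle inequality in $L^2$ then gives, for each unit vector $u\in\R^{d+2}$,
\[
\Big|\sqrt{u\cdot\Gamma_{2T}u}-\sqrt{u\cdot\Gamma_Tu}\Big|\le CT^{-1/4}.
\]
The constant is uniform for $a$ in compact subsets of $(0,\infty)$. So $\Gamma_{2^k}$ converges locally uniformly to a continuous limit. By \eqref{eq:moments}, $\Sigma$ is a block of this limit, and is therefore continuous. By \eqref{eq:deriv}, the derivatives of $\E[X_T]/T$ and $\E[R_T]/T$ converge locally uniformly along $T=2^k$. The functions themselves converge to $v$ and $\rho$, which are thus continuously differentiable. This completes the proof of Theorem \ref{thm:clt}. \qed

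\section{Generalisation to unbounded reinforcement}\label{sec:general}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Suppose first that $\sum_k1/f(k)<\infty$, and choose $z$ with $w(z)>0$. The probability that the walk only ever crosses the edge $\{o,z\}$ is at least
\[
w(z)\prod_{k\ge1}\frac{f(k)w(z)}{f(k)w(z)+1}>0.
\]
So the walk is not transient.

Suppose now that $\sum_k1/f(k)=\infty$. We pass to continuous time, where the walker jumps from $x$ to $xz$ at rate $f(k)w(z)$ if that edge has been crossed $k$ times. The jump chain is the $f$-reinforced walk. We split the jumps into two kinds. \emph{Free} jumps occur at the points of a Poisson process of rate $1$. Each carries independent marks $Z$ and $V$, where $Z$ has law $w$ and is the step taken, and $V$ is uniform on $[0,1]$. \emph{Extra} jumps occur at the remaining rates $(f(k)-1)w(z)$.

Only free jumps cross new edges, so finitely many edges are crossed in finite time. The number of crossings of each edge is dominated by a pure birth process with rates $f(k)$, which does not explode. Hence the process does not explode, and the expected number of sites visited by time $u$ is at most $1+u$.

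Let $T\ge1$ and $t=T^\lambda$. As in Definition \ref{def:jump}, call a free jump a $t$-jump if $Z\in S_t$ and $Vw(Z)\le c_0t^{-1-\gamma}$. Let $s$ be the time of the first $t$-jump after $T$. Then $\P(s>2T)\le\exp(-c_0T^{1-\lambda})$. Given the history before time $s$, the step $Z$ made at time $s$ is uniform on $S_t$. Let $x$ be the position just before this jump, and let $\Pi$ be the set of sites visited before time $s$.

Let $\X'$ be an independent copy of the process. From time $s$ until it next visits $\Pi$, the walk has the same jump rates as the translated copy $xZ\X'$, with one exception. At the site $xZ$ it has an additional rate $(f(1)-1)w(Z^{-1})$ of jumping to $x$. We can therefore couple the walk to follow $xZ\X'$ until either this path is in $\Pi$, or an independent clock with that additional rate rings. Average over $Z$, and use $\sum_{z\in S_t}w(z^{-1})\le1$. The conditional probability of a visit to $\Pi$ during $[s,s+3T]$ is then at most
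\[
\frac{|\Pi|(1+3T)+3Tf(1)}{|S_t|}.
\]
Since $\E[|\Pi|\,;\,s\le2T]\le1+2T$, the bound \eqref{eq:disjoint} holds in continuous time, with a constant that depends on $f(1)$. By the Borel--Cantelli lemma, almost surely every site is occupied only during a bounded set of times. As there is no explosion, the jump chain is transient.
\end{proof}

\end{document}
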